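\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
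\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bv}{\mathbf{v}}
\numberwithin{equation}{section}

\title{Newton polygons via $p$-adic Fourier theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Newton polygon of a $p$-divisible group over $\cO_C$ from the integer-valued polynomials on its lattice of Hodge--Tate periods. In particular, the largest slope is the exponent in Markov's inequality for this lattice. This describes all Newton strata of the Grassmannian, and the image of the period morphism of every isoclinic $p$-divisible group, by explicit inequalities between determinants.
\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be a complete algebraically closed extension of $\Qp$, with valuation ring $\cO$ and residue field $k$. Amice \cite{Am} determined which polynomials are integral on a given neighbourhood $\Zp+p^m\cO$ of $\Zp$, and her description of locally analytic distributions rests on this result. Schneider and Teitelbaum \cite{ST} replaced $\Zp$ by the integers of a $p$-adic field and the multiplicative group by a Lubin--Tate group. Their estimates were sharpened by Bannai and Kobayashi \cite{BK}.

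Kings and Sprang \cite{KS}, and independently Graham, van Hoften and Howe \cite{GHH}, extended the Fourier isomorphism to a free $\Zp$-module $T$ of rank $h$ with an arbitrary differential condition, that is, a subspace $W\subseteq\Hom_{\Zp}(T,C)$ of some dimension $d$. The character variety is then the generic fiber of the $p$-divisible group $G$ which Scholze and Weinstein \cite{SW} attach to $(T,W)$.

The pair $(T,W)$ is an object of linear algebra, but the Newton polygon of $G$ is hard to see in it. Its level sets are the Newton strata of Caraiani and Scholze \cite{CS} in the Grassmannian. The open stratum is an admissible locus in the sense of Rapoport and Zink \cite{RZ}. So are the images of period morphisms, whose description was asked for by Grothendieck \cite{Gr}. Hartl \cite{Ha}, Faltings \cite{Fal} and Scholze--Weinstein \cite{SW} characterized these sets by means of period rings or of the Fargues--Fontaine curve. The elementary condition of weak admissibility gives the right answer at points over discretely valued fields \cite{CF}, but it gives the right answer at all points only in exceptional cases \cite{CFS}.

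In this paper we show that the Newton polygon is what governs Amice's problem for $(T,W)$. The module $T$ maps to the dual space $V$ of $W$. Let $B\subset V$ be the $\cO$-module spanned by its image. Take the polynomials of degree at most $n$ on $V$ which are integral on $T+p^mB$, reduce them to functions $T\to k$, and let $H(n,m)$ be the dimension of the resulting space. If $\lambda_1\le\dots\le\lambda_h$ are the slopes of $G$, our main result (Theorem \ref{thm:hilbert}) is the formula
\[
	H(n,m)=(m+2)^{O(1)}\prod_{j=1}^h\min(n^{\lambda_j},p^m),
\]
uniformly in $n$ and $m$. It determines all the slopes. The largest one has a simpler meaning (Theorem \ref{thm:markov}): up to a bounded factor, $n^{\lambda_h}$ is the best constant $M(n)$ in Markov's inequality
\[
	\max_T|\partial_tP|\le M(n)\max_T|P|\qquad(t\in T,\ \deg P\le n).
\]

In both theorems one of the two bounds holds with a constant which does not depend on $W$. We use this to describe every Newton stratum, and the image of the period morphism of every isoclinic $p$-divisible group, by countably many inequalities between interpolation determinants with integer coefficients (Theorems \ref{thm:strata} and \ref{thm:period}). We are not aware of an earlier description of this kind. We do not treat period morphisms of non-isoclinic groups. In the opposite direction, the theorem of Colmez and Fontaine becomes a statement about polynomials. It gives a Schwarz lemma in several variables, of the type studied by Serre \cite{Se} and Robba \cite{Ro}, with the optimal exponent for every $\Zp$-lattice over a $p$-adic field (Corollary \ref{cor:schwarz}).

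From \cite{SW} we use the classification and the fact that $G$ is isotrivial modulo $p$. The inversion formula in Section \ref{sec:fourier} is the one used in dimension one in \cite{BK}. The link between slopes and the growth of a logarithm goes back to Dwork, and the way we pass from growth to Markov's inequality is borrowed from complex approximation theory.

\section{Polynomials with differential conditions}\label{sec:poly}

We normalize $|p|=p^{-1}$ and write $\fm$ for the maximal ideal of $\cO$. Fix a free $\Zp$-module $T$ with basis $t_1,\dots,t_h$ and a $C$-subspace $W\subseteq\Hom_{\Zp}(T,C)$ of dimension $d\geq1$. Put $V:=\Hom_C(W,C)$. The image of the natural map $\iota\colon T\to V$ spans $V$. We often omit $\iota$ from the notation. The $\cO$-span $B$ of $\iota(T)$ is free of rank $d$.

We regard $\Sym^\bullet W$ as the ring of polynomials on $V$, and write $\cP_n$ for the space of those of degree at most $n$. For a bounded subset $E\subset V$ put $\|P\|_E:=\sup_{x\in E}|P(x)|$. The derivative in the direction $t$ is denoted by $\partial_t$.

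\begin{definition}
Let $n\ge1$ and $m\ge0$. The \emph{Markov constant} of $(T,W)$ is
\[
	M(n):=\sup\{|\partial_tP(0)| : t\in T,\ P\in\cP_n,\ \|P\|_T\le1\}.
\]
The \emph{Hilbert function} $H(n,m)$ of $(T,W)$ is the dimension of the $k$-vector space of functions
\[
	T\to k,\quad t\mapsto P(t)\bmod\fm,\qquad\text{where } P\in\cP_n \text{ and } \|P\|_{T+p^mB}\le1 .
\]
\end{definition}

As $T$ is a group, we have $\|\partial_tP\|_T\le M(n)\|P\|_T$ for all $t\in T$ and $P\in\cP_n$.

\begin{example}
Let $T=\Zp$ and $V=C$. By \cite{Am}, the polynomials $\binom xj$ are orthonormal for $\|\cdot\|_T$, and the polynomials $\lfloor j/p^m\rfloor!\binom xj$ are orthonormal for $\|\cdot\|_{T+p^mB}$. Hence
\[
	M(n)=p^{\lfloor\log_pn\rfloor},\qquad H(n,m)=\min(n+1,p^{m+1}).
\]
\end{example}

In general, binomial polynomials give only the following crude information. Put
\[
	\Gamma_n:=\{\nu_1t_1+\dots+\nu_ht_h:\nu_j\in\{0,1,\dots,n\}\}.
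\]

\begin{lemma}\label{lem:binomial}
Let $P\in\cP_n$.
\begin{enumerate}
\item We have $\|P\|_T=\|P\|_{\Gamma_n}$.
\item If $n<p^l$, then $\|P\|_{T+p^lB}=\|P\|_T$. In particular, $\|\cdot\|_T$ is a norm.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $P$ on $T\cong\Zp^h$ is a polynomial of degree at most $n$. Its Mahler coefficients are integral linear combinations of its values on $\Gamma_n$, which gives (1).

For (2), it suffices by translation to bound $\|P\|_{p^lB}$. By Nakayama's lemma we may assume that $t_1,\dots,t_d$ is a basis of $B$. The Mahler coefficients of $P(u_1t_1+\dots+u_dt_d)$ are bounded by $\|P\|_T$. For $u\in p^l\cO$ and $0<j<p^l$, every factor in $\binom uj=\frac uj\prod_{0<i<j}\frac{u-i}i$ is integral. The claim follows.
\end{proof}

\section{\texorpdfstring{$p$}{p}-divisible groups and their slopes}\label{sec:pdiv}

By \cite[Theorem 5.2.1]{SW}, the functor $G\mapsto(T_p(G^\vee),\Lie G\otimes C)$ identifies $p$-divisible groups over $\cO$ with pairs as above, see \cite[Section 4]{KS}. Let $G$ correspond to $(T,W)$, and let $\omega$ be its module of invariant differentials. Then $T=\Hom(G,\mu_{p^\infty})$ and $V=\omega\otimes C$, and $\iota$ is the Hodge--Tate map.

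\begin{definition}
The \emph{slopes} $0\le\lambda_1\le\dots\le\lambda_h\le1$ of $(T,W)$ are the Newton slopes of $G_k$, normalized so that $\mu_{p^\infty}$ has slope $1$. The \emph{Newton polygon} joins the points $(i,\lambda_1+\dots+\lambda_i)$. It ends in $(h,d)$.
\end{definition}

Since $\iota(T)$ is free, the kernel of $\iota$ is a direct summand of $T$. It corresponds to an \'etale factor of $G$. Removing it does not change $M(n)$, $H(n,m)$ or the nonzero slopes. It is therefore enough to prove Theorems \ref{thm:markov} and \ref{thm:hilbert} for injective $\iota$, and \emph{we assume $\iota$ to be injective in all arguments up to the end of Section \ref{sec:hilbert}.} The letter $c$ denotes constants $\ge1$ which depend only on $(T,W)$ and may change from line to line.

A homomorphism $G\to\mu_{p^\infty}$ which factors through the \'etale quotient lies in $\ker\iota$. So $G$ is connected, and we view it as a formal group with coordinates $Z=(Z_1,\dots,Z_d)$, see \cite[Chapter II]{Me}. Over any coefficient ring, $\fn$ denotes the ideal $(Z_1,\dots,Z_d)$. Write
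\[
	y=(y_1,\dots,y_d)=\log_G(Z),\qquad y_i\equiv Z_i\bmod\fn^2 .
\]
The basis $dy_1,\dots,dy_d$ of $\omega$ gives coordinates $x_1,\dots,x_d$ on $V$ in which $\omega=\cO^d$. The Jacobian matrix $\partial y/\partial Z$ is invertible over $\cO[[Z]]$. By Taylor's formula, the coefficients of index $\alpha$ of $\log_G$ and of its inverse $\exp_G$ lie in $\alpha!^{-1}\cO$. Hence $p^{-1}\log_G(pZ)$ and $p^{-1}\exp_G(py)$ have integral coefficients. In particular, $\log_G$ is an automorphism of the closed polydisc $U_0$ of radius $p^{-2}$.

The slopes will enter through the next two lemmas. Define $\mu_1,\dots,\mu_d$ by listing $1/\lambda$ exactly $\lambda h_\lambda$ times for each slope $\lambda$ of multiplicity $h_\lambda$. Then
\begin{equation}\label{eq:mu}
	\sum_{i=1}^d\mu_i=h,\qquad\prod_{i=1}^d\min(n,p^{m\mu_i})=\prod_{j=1}^h\min(n^{\lambda_j},p^m).
\end{equation}

\begin{lemma}\label{lem:f}
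There are integers $a,e\ge1$ with $a\mu_i\in\mathbb Z$ and series $f_1,\dots,f_d\in\fn\subset\cO[[Z]]$ with the following properties, where $q_i:=p^{a\mu_i}$.
\begin{enumerate}
\item We have $C[[Z]]=C[[f_1,\dots,f_d]]$, and no $f_i$ vanishes in $k[[Z]]$.
\item For $j\ge0$ we have $f_i\circ[p^{aj}]\equiv f_i^{q_i^j}\bmod p$.
\item For $j\ge0$ the components of $[p^{aj+e}]$ lie in the ideal $(p,f_1^{q_1^j},\dots,f_d^{q_d^j})$ of $\cO[[Z]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorem 5.1.4]{SW}, the group $G_{\cO/p}$ is isogenous to the base change of a $p$-divisible group $G_0$ over $\Fpb$. By the Dieudonn\'e--Manin classification, we can take for $G_0$ a product of formal groups over $\Fp$ such that Frobenius satisfies $F^s=p^r$ on a factor of dimension $r$ and height $s$. If $a$ is a common multiple of these dimensions, then $p^a$ acts on $G_0$ by $X_i\mapsto X_i^{q_i}$ in suitable coordinates.

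Choose isogenies $\varphi\colon G\to G_0$ and $\psi\colon G_0\to G$ over $\cO/p$ with $\psi\varphi=p^e$. Let $f_i\in\fn$ be a lift of $\varphi^*X_i$. Adding $puZ_i$ to $f_i$ for a suitable $u\in\cO$, we can make the linear part of $(f_1,\dots,f_d)$ invertible over $C$. Since an isogeny over $k$ is injective on coordinate rings, (1) holds. As $\varphi$ commutes with $p^{aj}$, we get (2). The relation $\psi\varphi=p^e$ gives (3) for $j=0$. The general case follows by composing with $[p^{aj}]$ and using (2).
\end{proof}

Let $J_m$ be the ideal generated by the $d$ components of $[p^m]$.

\begin{lemma}\label{lem:length}
For $n,m\ge1$ we have
\[
	\dim_kk[[Z]]/(J_m+\fn^{n+1})\le\prod_{j=1}^h\min\bigl((pn)^{\lambda_j},p^m\bigr).
\]
\end{lemma}
\begin{proof}
Choose $l$ with $n<p^l\le pn$. The ring in question is a quotient of the coordinate ring of $G_k[p^m]\cap\ker F^l$. If $D$ is the contravariant Dieudonn\'e module of $G_k$, this group scheme has Dieudonn\'e module $D/(p^mD+F^lD)$. Its order is therefore $p^{\sum_j\min(a_j,m)}$, where $a_1\le\dots\le a_h$ are the exponents of the elementary divisors of $F^lD\subseteq D$. Mazur's inequality for $(D,F^l)$ says that $a_1+\dots+a_i\le l(\lambda_1+\dots+\lambda_i)$ for all $i$, see \cite[Theorem 1.4.1]{Ka}. Hence
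\[
	\sum_j\min(a_j,m)=\min_{0\le i\le h}\bigl(a_1+\dots+a_i+(h-i)m\bigr)\le\sum_j\min(l\lambda_j,m).\qedhere
\]
\end{proof}

\section{The Fourier transform on polynomials}\label{sec:fourier}

As in \cite[Section 4]{ST}, we define polynomials $P_\alpha$ on $V$ by
\[
	\delta_x:=\exp(x_1y_1+\dots+x_dy_d)=\sum_{\alpha\in\mathbb N^d}P_\alpha(x)Z^\alpha .
\]
The derivatives $\partial y_i/\partial Z_j$ are integral. Hence $\alpha!P_\alpha=\partial_Z^\alpha\delta_x|_{Z=0}$ lies in $\cO[x]$, and it equals $x^\alpha$ up to terms of smaller degree. With $|x|:=\max_i|x_i|$, this gives
\begin{equation}\label{eq:trivial}
	|P_\alpha(x)|\le\bigl(p^{1/(p-1)}\max(1,|x|)\bigr)^{|\alpha|}.
\end{equation}
For $t\in T$, the series $\delta_t$ is the homomorphism $t\colon G\to\widehat{\mathbb G}_m$, so it lies in $\cO[[Z]]$. Thus $\|P_\alpha\|_T\le1$ and $B\subseteq\omega$.

For $g\in C[[Z]]=C[[y]]$ and a polynomial $P$ put
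\[
	\langle g,P\rangle:=\bigl(P(\partial/\partial y)g\bigr)(0),\qquad\|P\|_G:=\max_\alpha|\langle Z^\alpha,P\rangle|.
\]
This is a perfect pairing between $C[[Z]]/\fn^{n+1}$ and $\cP_n$. It satisfies
\begin{equation}\label{eq:pairing}
	\langle\delta_xy^\beta,P\rangle=(\partial_x^\beta P)(x),\qquad\text{and hence}\qquad P=\sum_{|\alpha|\le\deg P}\langle Z^\alpha,P\rangle P_\alpha .
\end{equation}
If $g$ converges on the open unit polydisc, which is the character variety of \cite{KS}, then $\langle g,P\rangle$ is the integral of $P$ against the distribution with Fourier transform $g$.

Let $U_m$ be the preimage of $U_0$ under $[p^m]$ in the open unit polydisc. The map $[p^m]\colon U_m\to U_0$ is a finite \'etale Galois covering with group $G[p^m](\cO)$. We write $|g|_{U_m}$ for the supremum norm.

\begin{proposition}\label{prop:inversion}
For an analytic function $g$ on $U_m$ and a polynomial $P$ we have
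\[
	|\langle g,P\rangle|\le p^{mh}\,|g|_{U_m}\,\|P\|_{T+p^{m-2}\omega}.
\]
\end{proposition}
\begin{proof}
For $t\in T$, the average
\[
	p^{-mh}\sum_{\zeta\in G[p^m](\cO)}(\delta_t^{-1}g)(z+_G\zeta)
\]
is of the form $g_t\circ[p^m]$ with $g_t$ analytic on $U_0$, and $|g_t|_{U_0}\le p^{mh}|g|_{U_m}$. The pairing $(t,\zeta)\mapsto\delta_t(\zeta)$ between $T/p^mT$ and $G[p^m](\cO)$ is perfect. By the orthogonality of characters,
\[
	g=\sum_t\delta_t\cdot(g_t\circ[p^m]),
\]
where $t$ runs through representatives of $T/p^mT$. Write $g_t=\sum_\beta c_{t,\beta}y^\beta$, so that $|c_{t,\beta}|\le p^{2|\beta|}|g_t|_{U_0}$. By \eqref{eq:pairing},
\[
	\langle g,P\rangle=\sum_{t,\beta}c_{t,\beta}\,p^{m|\beta|}(\partial_x^\beta P)(t).
\]
Cauchy's inequality $|(\partial_x^\beta P)(t)|\le p^{(m-2)|\beta|}\|P\|_{t+p^{m-2}\omega}$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:norms}
For $n\ge1$ and $P\in\cP_n$ we have $\|P\|_G\le cn^h\|P\|_T$.
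\end{corollary}
\begin{proof}
Choose $b\ge0$ with $p^b\omega\subseteq B$ and $l$ with $n<p^l\le pn$. Apply Proposition \ref{prop:inversion} to $g=Z^\alpha$ and $m=l+b+2$, and use Lemma \ref{lem:binomial}(2).
\end{proof}

The factor $n^h$ disappears after taking powers. This gives an analogue of the Bernstein--Walsh inequality.

\begin{proposition}\label{prop:BW}
Let $x\in V$ and $R\ge1$ satisfy $|P_\alpha(x)|\le R^{|\alpha|}$ for all $\alpha$. Then $|P(x)|\le R^n\|P\|_T$ for all $P\in\cP_n$.
\end{proposition}
\begin{proof}
We may assume $n\ge1$. Applying \eqref{eq:pairing} and Corollary \ref{cor:norms} to $P^j$, we get
\[
	|P(x)|^j\le R^{jn}\|P^j\|_G\le c(jn)^hR^{jn}\|P\|_T^j .
\]
Take $j$-th roots and let $j\to\infty$.
\end{proof}

As a first application, we recover the lattice $\omega$ from $T$. The last assertion below is well known, compare \cite[Chapter II]{Far}.

\begin{corollary}\label{cor:omega}
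We have
\[
	\omega=\{x\in V:|P(x)|\le p^{n/(p-1)}\|P\|_T\text{ for all $n$ and all }P\in\cP_n\}.
\]
In particular, $p\omega\subseteq B\subseteq\omega$.
\end{corollary}
\begin{proof}
The elements of $\omega$ satisfy these inequalities by \eqref{eq:trivial} and Proposition \ref{prop:BW}. Suppose $|x|=|x_i|>1$, and let $\alpha$ be $p^l$ times the $i$-th unit vector. Then $|P_\alpha(x)|=|x|^{p^l}p^{(p^l-1)/(p-1)}$, so the inequality fails for $P_\alpha$ if $l$ is large. For the last assertion, let $P$ run through the linear forms dual to a basis of $B$.
\end{proof}

\section{Markov's inequality and the largest slope}

\begin{theorem}\label{thm:markov}
For every pair $(T,W)$ there is a constant $c$ such that
\[
	p^{-3}n^{\lambda_h}<M(n)\le c\,n^{\lambda_h}\qquad\text{for all }n\ge1.
\]
\end{theorem}
\begin{proof}
We begin with the upper bound. Let $j\ge0$ be minimal with $p^{aj}\ge n^{\lambda_h}$, and put $m:=aj+e+1$. Then $p^m\le cn^{\lambda_h}$. Since $\mu_i\ge1/\lambda_h$, we have $q_i^j\ge n$ for all $i$.

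Let $z$ be a point of the closed polydisc of radius $p^{-1/n}$. Then $|f_i(z)|^{q_i^j}\le p^{-1}$. By Lemma \ref{lem:f}(3) we get $|[p^{aj+e}](z)|\le p^{-1}$, and so $[p^m](z)\in U_0$. Hence $p^my=\log_G\circ[p^m]$ is bounded by $p^{-2}$ on this polydisc. For $x\in p^m\omega$, the series $\delta_x$ therefore converges on it and is bounded by $1$. This means $|P_\alpha(x)|\le p^{|\alpha|/n}$. Proposition \ref{prop:BW} now gives
\[
	\|P\|_{p^m\omega}\le p\,\|P\|_T\qquad(P\in\cP_n).
\]
As $T\subset\omega$, Cauchy's inequality yields $M(n)\le p^{m+1}\le cn^{\lambda_h}$.

For the lower bound, note that the coefficient of $Z^\alpha$ in $y_i$ is $(\partial P_\alpha/\partial x_i)(0)$. Since $\|P_\alpha\|_T\le1$ and $p\omega\subseteq B$, the coefficients of $\log_G$ in degrees at most $n$ are bounded by $pM(n)$. In particular $pM(n)\ge1$. Let now $m\ge0$ be the integer with $p^{m-1}<pM(n)\le p^m$. Then $p^m\log_G$ is integral modulo $\fn^{n+1}$, and so
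\[
	[p^{m+1}]=\exp_G(p\cdot p^m\log_G)\equiv0\mod(p,\fn^{n+1}).
\]
Thus composition with $[p^{a(m+1)}]$ multiplies orders of vanishing in $k[[Z]]$ by at least $(n+1)^a$. By Lemma \ref{lem:f}, the order of the reduction of $f_i$ is finite and positive, and it is multiplied by exactly $q_i^{m+1}$. Choosing $i$ with $\mu_i=1/\lambda_h$, we find
\[
	(n+1)^{\lambda_h}\le p^{m+1}<p^3M(n).\qedhere
\]
\end{proof}

\section{The Hilbert function and the Newton polygon}\label{sec:hilbert}

We can now prove the main result. Put
\[
	\Pi(n,m):=\prod_{j=1}^h\min(n^{\lambda_j},p^m).
\]

\begin{theorem}\label{thm:hilbert}
For every pair $(T,W)$ there is a constant $c$ such that
\[
	c^{-1}(m+1)^{-h}\,\Pi(n,m)\le H(n,m)\le p^{3h}h^d(m+3)^d\,\Pi(n,m)
\]
for all $n\ge1$ and $m\ge0$.
\end{theorem}

\begin{proof}[Proof of the upper bound]
Put $m':=m+3$ and $R:=hm'$. Let $P\in\cP_n$ satisfy $\|P\|_{T+p^mB}\le1$. Every $g$ in the ideal $J_{m'}^R$ of $\cO[[Z]]$ satisfies $|g|_{U_{m'}}\le p^{-2R}$. Moreover $p^{m'-2}\omega\subseteq p^mB$ by Corollary \ref{cor:omega}. So Proposition \ref{prop:inversion} shows
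\begin{equation}\label{eq:kill}
	\langle g,P\rangle\in\fm\qquad\text{for all }g\in J_{m'}^R+\fn^{n+1}.
\end{equation}

The $\cO$-module $A:=\cO[[Z]]/(J_{m'}^R+\fn^{n+1})$ is finitely generated, so it is generated by $r:=\dim_k(A\otimes k)$ elements. Consequently, any $r+1$ elements of $A$ satisfy a linear relation with coefficients in $\cO$ which are not all in $\fm$. Apply this to $\delta_{s_0},\dots,\delta_{s_r}$ for given $s_0,\dots,s_r\in T$. By \eqref{eq:pairing} and \eqref{eq:kill}, we obtain a nontrivial relation between the values $P(s_i)\bmod\fm$, whose coefficients do not depend on $P$. Hence $H(n,m)\le r$.

To bound $r$, we filter $A\otimes k$ by the powers of $J_{m'}$. There are at most $R^d$ monomials of degree less than $R$ in the $d$ generators of this ideal. By Lemma \ref{lem:length},
\[
	r\le R^d\dim_kk[[Z]]/(J_{m'}+\fn^{n+1})\le R^dp^{3h}\,\Pi(n,m).\qedhere
\]
\end{proof}

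\begin{proof}[Proof of the lower bound]
We have $H(n,m)\ge1$ and $\Pi(n,m)\le p^{mh}$, so we may assume that $m$ is large. Since $\lambda_1\ge1/h$, the number $\Pi(n,m)$ does not depend on $n$ for $n\ge p^{mh}$. As $H(n,m)$ is nondecreasing in $n$, we may also assume $n\le p^{mh}$. By Corollary \ref{cor:norms}, there is then a positive integer $n'\le c(m+1)$ with
\[
	\|P\|_G\le p^{n'}\|P\|_T\qquad(P\in\cP_n).
\]
Let $l$ be minimal with $p^l>n'$, and let $j$ be maximal with $aj+e+1+l\le m$. Then $j\ge0$ because $m$ is large, and
\begin{equation}\label{eq:j}
	p^{aj}\ge c^{-1}(m+1)^{-1}p^m .
\end{equation}
Put $m_0:=aj+e$. Let $I$ be the ideal of $C[[Z]]$ generated by the $f_i^{q_i^j}$, and let
\[
	E:=\{P\in\cP_n:\langle I,P\rangle=0\}.
\]

\emph{Step 1: the dimension of $E$.} By Lemma \ref{lem:f}(1), the $f_i$ are formal coordinates over $C$. So $\dim E=\dim C[[Z]]/(I+\fn^{n+1})$ is the number of $\beta\in\mathbb N^d$ with $|\beta|\le n$ and $\beta_i<q_i^j$ for all $i$. With \eqref{eq:mu} and \eqref{eq:j}, this gives
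\[
	\dim E\ge d^{-d}\prod_{i=1}^d\min(n,p^{aj\mu_i})\ge c^{-1}(m+1)^{-h}\,\Pi(n,m).
\]

\emph{Step 2: for $P\in E$ we have $\|P\|_{T+p^{m_0}\omega}\le p^{n'}\|P\|_T$.} By Lemma \ref{lem:f}(3), we have $[p^{m_0}]\equiv pu\bmod I$, where the components of $u$ are integral series without constant term. For $t\in T$ and $b\in\omega$ we get
\[
	\delta_{t+p^{m_0}b}=\delta_t\cdot(\delta_b\circ[p^{m_0}])\equiv\delta_t\sum_\alpha p^{|\alpha|}P_\alpha(b)u^\alpha\mod I.
\]
The right hand side lies in $\cO[[Z]]$ by \eqref{eq:trivial}. Pairing with $P$ gives
\[
	|P(t+p^{m_0}b)|\le\|P\|_G\le p^{n'}\|P\|_T .
\]

\emph{Step 3: for $P\in E$ we have $\|P\|_{T+p^mB}=\|P\|_T$.} Fix $t\in T$ and put $Q(x):=P(t+p^{m_0+1}x)$. By Step 2, the coefficient of $x^\beta$ in $Q$ has absolute value at most $p^{n'-|\beta|}\|P\|_T$. So we can write $Q=Q_0+Q_1$ with $Q_0\in\cP_{n'}$ and $\|Q_1\|_\omega\le\|P\|_T$. Since $\|Q\|_T\le\|P\|_T$, we also have $\|Q_0\|_T\le\|P\|_T$. Lemma \ref{lem:binomial}(2), applied to $Q_0$, now shows $\|Q\|_{p^lB}\le\|P\|_T$. The claim follows from $m_0+1+l\le m$.

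\emph{Step 4: conclusion.} By Lemma \ref{lem:binomial}(1), the space $E$ with the norm $\|\cdot\|_T$ embeds isometrically into $C^{\Gamma_n}$. Gaussian elimination produces a basis of $E$ of elements of norm $1$ whose reductions are linearly independent functions on $\Gamma_n$. By Step 3, these polynomials are integral on $T+p^mB$. Hence $H(n,m)\ge\dim E$, and Step 1 finishes the proof.
\end{proof}

\begin{corollary}\label{cor:legendre}
For every real number $s>0$ we have
\[
	\lim_{n\to\infty}\frac{\log H(n,\lfloor s\log_pn\rfloor)}{\log n}=\sum_{j=1}^h\min(\lambda_j,s).
\]
\end{corollary}

The right hand side $L(s)$ and the Newton polygon determine each other:
\begin{equation}\label{eq:legendre}
\begin{aligned}
	L(s)&=\min_{0\le i\le h}\bigl(\lambda_1+\dots+\lambda_i+(h-i)s\bigr),\\
	\lambda_1+\dots+\lambda_i&=\max_{0\le s\le1}\bigl(L(s)-(h-i)s\bigr).
\end{aligned}
\end{equation}

\section{Newton strata and period domains}\label{sec:strata}

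From now on, $\iota$ need not be injective. We first express $M(n)$ and $H(n,m)$ by determinants. Choose any linear coordinates on $V$, put $N:=\binom{n+d}d$, and let $\bv(x):=(x^\alpha)_{|\alpha|\le n}\in C^N$. For $s\in\Gamma_n$ define column vectors $\bv_{s,\gamma}$ by
\[
	\bv(s+u_1t_1+\dots+u_ht_h)=\sum_{\gamma\in\mathbb N^h,\ |\gamma|\le n}\bv_{s,\gamma}\,u^\gamma .
\]
Their entries are universal polynomials with integer coefficients in the coordinates of $\iota(t_1),\dots,\iota(t_h)$. A change of coordinates on $V$ multiplies all $N\times N$ determinants formed from these columns by the same factor. So a comparison of their absolute values is a condition on the point $W$ of the Grassmannian.

\begin{definition}
Let $\Delta_n$ be the largest absolute value of a determinant formed from $N$ columns $\bv_{s,0}$. Let $\Delta_n'$ be the largest absolute value of a determinant formed from $N-1$ columns $\bv_{s,0}$ and one column $\bv_{0,\gamma}$ with $|\gamma|=1$.
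\end{definition}

\begin{lemma}\label{lem:det}
We have $M(n)=\Delta_n'/\Delta_n$. Further, consider the matrix with columns $p^{m|\gamma|}\bv_{s,\gamma}$, and those of its $N\times N$ minors whose absolute value is largest. Then $H(n,m)$ is the greatest number of columns with $\gamma=0$ that occur in one such minor.
\end{lemma}
\begin{proof}
We identify $\cP_n$ with the dual of $C^N$ in such a way that $\bv(x)$ is evaluation at $x$. Recall that among finitely many generators of an $\cO$-lattice in $C^N$, a subset of $N$ elements is a basis if and only if its determinant has the largest possible absolute value.

Let $\Lambda$ be the lattice spanned by the $\bv_{s,0}$. By Lemma \ref{lem:binomial}, its dual is the unit ball of $\|\cdot\|_T$. The columns $\bv_{0,\gamma}$ with $|\gamma|=1$ are the functionals $P\mapsto\partial_{t_j}P(0)$. So $M(n)$ is the maximum of their norms with respect to $\Lambda$. By Cramer's rule, this is $\Delta_n'/\Delta_n$.

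Let $\Lambda'$ be the lattice spanned by all $p^{m|\gamma|}\bv_{s,\gamma}$. Lemma \ref{lem:binomial}(1), applied to the translates of $P$, gives $\|P\|_{T+p^mB}=\|P\|_{\Gamma_n+p^mB}$. Hence the dual of $\Lambda'$ is the unit ball of $\|\cdot\|_{T+p^mB}$. So $H(n,m)$ is the dimension of the span of the $\bv_{s,0}$ in $\Lambda'\otimes k$. A basis of this span can be completed to a basis of $\Lambda'\otimes k$ by other columns, and the claim follows.
\end{proof}

Each Newton stratum is a Boolean combination of the finitely many sets described in the second part of the next theorem.

\begin{theorem}\label{thm:strata}
Let $G$ be the $p$-divisible group attached to $(T,W)$.
\begin{enumerate}
\item The group $G_k$ is isoclinic if and only if there is an $n\ge1$ with
\[
	\Delta_n'\le p^{-3}\,n^{d/h+1/h^2}\,\Delta_n .
\]
\item Let $\nu_1\le\dots\le\nu_h$ be the slopes of a $p$-divisible group over $k$ of height $h$ and dimension $d$. Put $w:=h!$ and $\sigma_i:=\sum_j\min(w\nu_j,i)$. The Newton polygon of $G_k$ lies on or above the polygon with slopes $\nu_j$ if and only if for each $i\in\{1,\dots,w\}$ there is an integer $u\ge1$ with
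\[
	H(p^{wu},iu)>p^{3h}h^d(iu+3)^d\,p^{(\sigma_i-1)u}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
The slopes have denominators at most $h$. So $\lambda_h=d/h$ if $G_k$ is isoclinic, and $\lambda_h\ge d/h+1/h^2$ otherwise. By Theorem \ref{thm:markov} and Lemma \ref{lem:det}, the inequality in (1) holds for all large $n$ in the first case and for no $n$ in the second.

For (2), we have $\Pi(p^{wu},iu)=p^{\tau_iu}$, where $\tau_i:=wL(i/w)$. Both $\tau_i$ and $\sigma_i$ are integers. By Theorem \ref{thm:hilbert}, the inequality holds for all large $u$ if $\tau_i\ge\sigma_i$, and for no $u$ if $\tau_i\le\sigma_i-1$. The functions $L(s)$ and $\sum_j\min(\nu_j,s)$ vanish at $0$ and are affine between consecutive multiples of $1/w$. So the condition in (2) says that $L(s)\ge\sum_j\min(\nu_j,s)$ on $[0,1]$. We conclude by \eqref{eq:legendre}.
\end{proof}

To pass to period morphisms, we use the Fargues--Fontaine curve $\cX$ of $C$ with its point $i_\infty$ of residue field $C$, see \cite{FF}. Every vector bundle on $\cX$ is a direct sum of semistable ones. Semistable bundles of slope zero are trivial, and tensor products of semistable bundles are semistable. By \cite[Sections 5.1 and 5.2]{SW}, the isocrystal of $G$ defines a bundle $\cE(G)$ with slopes $\lambda_1,\dots,\lambda_h$, and $\cE(G)\supseteq T_p(G)\otimes\cO_\cX$ is the modification at $i_\infty$ given by $\Lie G\otimes C\subseteq T_p(G)\otimes C(-1)$. Dually,
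\begin{equation}\label{eq:K}
	\cK:=\ker(T\otimes\cO_\cX\to i_{\infty*}V)\quad\text{has the slopes}\quad-\lambda_1,\dots,-\lambda_h .
\end{equation}

Let $\mathbb X$ be an isoclinic $p$-divisible group over $\Fpb$ of height $h_0$ and dimension $d_0\ge1$. Fix an embedding of the Witt vectors of $\Fpb$ into $\cO$, and let $D_C$ be the covariant Dieudonn\'e module of $\mathbb X$ tensored with $C$. The period morphism of \cite{RZ} sends a deformation of $\mathbb X$ up to quasi-isogeny to its rational Lie algebra, which is a $d_0$-dimensional quotient of $D_C$. To any $d_0$-dimensional quotient $\xi\colon D_C\to Q$ we attach
\begin{equation}\label{eq:periodpair}
	T:=\End(\mathbb X),\qquad V:=\Hom_C(D_C,Q),\qquad\iota(t):=\xi\circ t .
\end{equation}
As $\mathbb X$ is isoclinic, we have $T\otimes C=\End_C(D_C)$. So $\iota(T)$ spans $V$, and these data come from a pair $(T,W)$.

\begin{theorem}\label{thm:period}
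The quotient $\xi$ lies in the image of the period morphism of $\mathbb X$ if and only if the determinants of \eqref{eq:periodpair} satisfy
\[
	\Delta_n'\le p^{-3}\,n^{(d_0+1)/h_0}\,\Delta_n
\]
for some $n\ge1$.
\end{theorem}
\begin{proof}
Let $\cE$ be the bundle attached to $\mathbb X$. It is semistable of rank $h_0$ and degree $d_0$, and its fiber at $i_\infty$ is $D_C$. The bundle $\cF:=\ker(\cE\to i_{\infty*}Q)$ has degree zero. By \cite[Theorem 6.2.1]{SW}, the point $\xi$ lies in the image of the period morphism if and only if $\cF$ is trivial. If $\nu$ is the smallest slope of $\cF$, then $\nu=0$ in this case and $\nu\le-1/h_0$ otherwise.

We have $\cE^\vee\otimes\cE=T\otimes\cO_\cX$. Tensoring the definition of $\cF$ with $\cE^\vee$, we see that the bundle $\cK$ of \eqref{eq:periodpair} is $\cE^\vee\otimes\cF$. By \eqref{eq:K}, the largest slope of $(T,W)$ is $d_0/h_0-\nu$. Now apply Theorem \ref{thm:markov} and Lemma \ref{lem:det}.
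\end{proof}

\section{Lattices over discretely valued fields}

We finally read our results in the other direction. Let
\[
	\mu(T):=\min_{V'\subsetneq V}\frac{\rk_{\Zp}(\text{image of $T$ in }V/V')}{\dim_C(V/V')},
\]
where $V'$ runs through the proper $C$-subspaces of $V$. This is the generalized Dirichlet exponent of \cite{Wa}, with ranks taken over $\Zp$.

\begin{theorem}\label{thm:discrete}
Suppose that $W$ is defined over a complete discretely valued subfield $K\subset C$ with perfect residue field. Then the numbers $\lambda_j$ in Theorems \ref{thm:markov} and \ref{thm:hilbert} are the slopes of the lower convex hull of the points $(\rk T',\dim C\iota(T'))$, where $T'$ runs through the submodules of $T$. In particular, $\lambda_h=1/\mu(T)$ and
\[
	p^{-3}n^{1/\mu(T)}<M(n)\le c\,n^{1/\mu(T)}.
\]
\end{theorem}
\begin{proof}
Consider the trivial isocrystal on $T$, with the filtration of $T\otimes K$ which has its jumps in $-1$ and $0$, and whose step $\mathrm{Fil}^0$ is the annihilator of $W$. The vector bundle attached to this filtered isocrystal is $\cK$. The subisocrystals correspond to the saturated submodules $T'\subseteq T$, and $T'$ has degree $-\dim C\iota(T')$. In the form given in \cite[Section 10.5]{FF}, the theorem of Colmez and Fontaine \cite{CF} says that a filtered isocrystal over $K$ and its vector bundle have the same Harder--Narasimhan polygon. With \eqref{eq:K}, this is the first claim. The last slope of the convex hull is the maximum of $(d-\dim C\iota(T'))/(h-\rk T')$ over all $T'$ of rank less than $h$, which is $1/\mu(T)$.
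\end{proof}

For a power series $g=\sum g_\beta x^\beta$ on $C^d$ we write $|g|_R:=\sup_\beta|g_\beta|R^{|\beta|}$.

\begin{corollary}\label{cor:schwarz}
Let $K$ be as above, and let $T\subset\cO_K^d$ be a finitely generated $\Zp$-module which spans $K^d$. There is a constant $c$ with the following property. Let $S\subseteq T$ meet every coset of $p^mT$, and let $1\le n\le c^{-1}p^{m\mu(T)}$. Then:
\begin{enumerate}
\item We have $\|P\|_S=\|P\|_T$ for all $P\in\cP_n$.
\item For $R>1$ and every power series $g$ with $|g|_R<\infty$ we have
\[
	|g|_1\le c^n\max\bigl(\|g\|_S,\ R^{-n-1}|g|_R\bigr).
\]
\end{enumerate}
In neither statement can $\mu(T)$ be replaced by a larger number.
\end{corollary}
\begin{proof}
If $c$ is large enough, then $M(n)\le p^{m-2}$ by Theorem \ref{thm:discrete}. For $s,t\in T$, Taylor's formula gives
\[
	|P(s+p^mt)-P(s)|\le\max_{i\ge1}\frac{p^{-2i}}{|i!|}\,\|P\|_T\le p^{-1}\|P\|_T .
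\]
This proves (1). By \eqref{eq:trivial} and Proposition \ref{prop:BW}, we have $|P|_1\le c^n\|P\|_T$ for $P\in\cP_n$. Let $P$ be the part of $g$ of degree at most $n$. Then $|g-P|_1\le R^{-n-1}|g|_R$, and (2) follows from (1).

Finally, let $V'$ realize the minimum in the definition of $\mu(T)$, and put $d':=\dim V/V'$. The map from $T$ onto its image in $V/V'$ splits. So we can choose $S$ in such a way that its image in $V/V'$ has only $p^{md'\mu(T)}$ elements. By counting dimensions, there is a nonzero polynomial $P$ of degree at most $d'p^{m\mu(T)}$ which vanishes on $S$. For $n\ge\deg P$ it violates (1), and it violates (2) as $R\to\infty$.
\end{proof}

\begin{example}
Let $L$ be a finite extension of $\Qp$ and $\Sigma$ a nonempty set of embeddings of $L$ into $C$. Take $T=\cO_L$ and $V=C^\Sigma$. This is the case of the $\Sigma$-analytic functions of \cite{KS}. The group $G$ has complex multiplication by $L$, so it is isoclinic of slope $\lambda=|\Sigma|/[L:\Qp]$. Hence $M(n)$ has the order of magnitude $n^\lambda$, and
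\[
	H(n,m)=(m+2)^{O(1)}\min\bigl(n^{|\Sigma|},p^{m[L:\Qp]}\bigr).
\]
For $|\Sigma|=1$, the transition at $n=p^{m[L:\Qp]}$ is the one familiar from \cite{Am} and \cite{BK}.
\end{example}

\begin{remark}
The hypothesis on $K$ in Theorem \ref{thm:discrete} cannot be dropped. By Viehmann's theorem \cite{Vi}, every Hodge--Newton indecomposable stratum meets the weakly admissible locus. This applies to the slopes $(\frac13,\frac13,\frac13,\frac12,\frac12)$. For a suitable $C$, there is therefore a lattice $T\subset C^2$ of rank $5$ with $\mu(T)=5/2$ whose Markov constant grows like $n^{1/2}$. For a lattice over a $p$-adic field with $\mu(T)=5/2$, it grows like $n^{2/5}$.
\end{remark}

\end{document}
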